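\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Ss}{\mathbf{S}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\Hh}{\mathcal{H}^1}
\newcommand{\M}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\curl}{curl}
\newcommand{\step}[1]{\smallskip\noindent\emph{Step #1.}}

\begin{document}

\title[Vortices open into straight cracks]{Vortices open into straight cracks:\\ ground states of Ginzburg-Landau models with free discontinuities}
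\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the Ginzburg-Landau model of Goldman, Merlet and Millot, a vortex splits into $m$ vortices of degree $1/m$, which repel each other and are tied together by a Steiner forest of discontinuities. We determine the resulting configuration. For every $m$, the only stable shape of an isolated unit vortex is a straight segment of length $\pi(1-1/m)$, with the fractional vortices at the Gauss-Lobatto nodes. We also solve the case $m=\infty$, which is the Mumford-Shah problem for circle valued maps. Among all $SBV$ maps of degree one in the plane, the unique minimizer has a straight crack of length $\pi$. From these two results we obtain the ground states in large domains, and their energy up to a vanishing error. A blow-up at one end of the crack gives a short proof of the theorem of Bonnet and David on the minimality of the crack tip. Finally, we show that for prescribed vortices a single optimal tree can be arbitrarily large, which answers a question of Goldman, Merlet and Millot.
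\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article is about the shape of a vortex in a medium that is allowed to crack. In the classical Ginzburg-Landau theory \cite{BBH} a unit vortex is a point. If the order parameter may jump, at a cost proportional to length, the vortex can lower its energy by spreading its degree along a set of discontinuities. We identify the optimal set.

Fix a smooth bounded convex domain $\Omega\subset\R^2\simeq\C$, a smooth map $g:\partial\Omega\to\Ss^1$ of degree $d\geq1$, and a line tension $\lambda>0$. For an integer $m\geq2$, Goldman, Merlet and Millot \cite{GMM} introduced the energy
\[
F_{\eps,\lambda}(u):=\frac12\int_\Omega|\nabla u|^2\,dx+\frac1{4\eps^2}\int_\Omega(1-|u|^2)^2\,dx+\lambda\Hh(J).
\]
Here $u\in SBV^2(\Omega;\C)$ may only jump through multiplication by an $m$-th root of unity, and $u^m=g^m$ on $\partial\Omega$. The set $J$ is the jump set $J_u$ together with the part of $\partial\Omega$ where $u\neq g$. In \cite{GMM} one has $\lambda=1$. A dilation of $\Omega$ by the factor $\lambda$ reduces the general case to that one, so large tension and large domains are the same regime.

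By \cite[Theorems 1.1 and 1.2]{GMM}, minimizers develop $md$ vortices of degree $1/m$ as $\eps\to0$. Their positions $a=(a_1,\dots,a_{md})$ solve
\begin{equation}\label{Em}
E^m_\lambda:=\min_a\Big\{\frac1{m^2}\W(a)+\lambda\Lambda(a)\Big\}.
\end{equation}
The function $\W$ is the renormalized energy for the boundary datum $g^m$. The quantity $\Lambda(a)$ is the least length of a compact set containing the $a_k$, each of whose components contains a multiple of $m$ of them. The limiting jump set $J$ is a forest achieving $\Lambda(a)$. We call such a pair $(a,J)$ a \emph{ground state}.

We also consider the endpoint $m=\infty$, in which every jump of the phase is allowed. The modulus then has no need to vanish, and the energy becomes the Mumford-Shah functional for circle valued maps:
\begin{equation}\label{Einf}
E^\infty_\lambda:=\min\Big\{\frac12\int_\Omega|\nabla u|^2\,dx+\lambda\Hh(J):u\in SBV^2(\Omega;\Ss^1)\Big\}.
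\end{equation}
Its minimizers are the ground states for $m=\infty$.

\subsection{Heuristics}
The fractional vortices behave like equal charges held together by an elastic network. One might expect them to spread in all directions along a branched tree. For three points joined by a network of length one, however, the product of the mutual distances is $3^{-3/2}$ for the equilateral triangle and $1/4$ for equally spaced collinear points. The segment is better.

The general reason is an instability of the kind found by Earnshaw \cite{Ear}. Two of the branches at a triple junction can be translated, with one \emph{complex} parameter, without changing the length. The logarithmic energy is harmonic in this parameter, so it has no minimum.

For $m=\infty$ the crack may also have many components, which act as insulated conductors with integer charges. The energy is again harmonic under the translation of a component. Integrality prevents any gain from sending the component to infinity. Hence the components can be brought into contact one after the other without increasing the energy.

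\subsection{Motivation}
The model of \cite{GMM} comes from the ripple phase of lipid bilayers, where vortices split into pairs of half vortices. Limit energies of the same type arise for generalized $XY$ models \cite{BCDP}, on surfaces \cite{BC}, and in ferronematics \cite{CDS}. The analysis in \cite{GMM} stops at \eqref{Em}. The authors point out that this problem combines two minimizations which can rarely be solved separately. They also ask how many vortices a single tree can carry \cite[Section 4.1]{GMM}.

Problem \eqref{Einf} goes back to Carriero and Leaci \cite{CL}. De Luca, Scala and Van Goethem \cite{DSV} proposed it as a model for vortices and screw dislocations, and found its $\Gamma$-limit at the order $\log\lambda$. See \cite{BMS} for related functionals. To our knowledge, neither the next order nor the shape of the core was known. The difficulty is the usual one for the Mumford-Shah functional, namely that competitors may have arbitrarily many components. Even for the crack tip, minimality is the subject of the monograph of Bonnet and David \cite{BD}.

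\subsection{Main results}
We begin with an isolated unit vortex and unit tension. For $z\in\C^m$, let $\St(z)$ be the least length of a connected compact set containing $z_1,\dots,z_m$, and set
\[
\mathcal S_m(z):=-\frac{\pi}{m^2}\sum_{k\neq l}\log|z_k-z_l|+\St(z).
\]
Let $-1=\xi_1<\dots<\xi_m=1$ be the Gauss-Lobatto nodes, that is, the zeros of $(1-x^2)P_{m-1}'(x)$, where $P_{m-1}$ is the Legendre polynomial. We put
\[
\Delta_m:=\prod_{k\neq l}|\xi_k-\xi_l|,\qquad \ell_m:=\pi\Big(1-\frac1m\Big),\qquad \kappa_m:=\ell_m-\ell_m\log\frac{\ell_m}2-\frac\pi{m^2}\log\Delta_m .
\]

\begin{theorem}\label{thmA}
Let $m\geq2$. Up to rigid motions and relabeling, the only local minimizer of $\mathcal S_m$ is $\frac{\ell_m}{2}(\xi_1,\dots,\xi_m)$. In particular $\min\mathcal S_m=\kappa_m$, and
\begin{equation}\label{FS}
\prod_{k\neq l}|z_k-z_l|\leq\Delta_m\Big(\frac{\St(z)}2\Big)^{m(m-1)}\qquad\text{for every }z\in\C^m .
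\end{equation}
\end{theorem}

For $m=\infty$, we call $u\in SBV^2_\loc(\R^2;\Ss^1)$ a \emph{unit vortex} if $\Hh(J_u)<\infty$ and if, for all $r$ outside a set of finite measure, $u|_{\partial B_r}$ belongs to $H^1$ and has degree one. On such a circle $\frac12\int_{\partial B_r}|\nabla u|^2\geq\pi/r$. We may therefore define, with values in $(-\infty,+\infty]$,
\[
D(u):=\lim_{R\to\infty}\Big\{\frac12\int_{B_R}|\nabla u|^2\,dx-\pi\log R\Big\},\qquad \M(u):=D(u)+\Hh(J_u).
\]
Set $\ell_\infty:=\pi$, $\kappa_\infty:=\pi+\pi\log(4/\pi)$, and
\[
u_\star(z):=\frac{z+\sqrt{z^2-\pi^2/4}}{\big|z+\sqrt{z^2-\pi^2/4}\big|},\qquad z\in\C\setminus[-\pi/2,\pi/2],
\]
where the square root behaves like $z$ at infinity.

\begin{theorem}\label{thmB}
Every unit vortex satisfies
\begin{equation}\label{sharp}
D(u)\geq\pi\log\frac{4}{\Hh(J_u)} .
\end{equation}
Consequently $\M(u)\geq\kappa_\infty$. Equality $\M(u)=\kappa_\infty$ holds if and only if $u=u_\star$, up to a translation, a rotation and a constant phase factor.
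\end{theorem}

Nothing is assumed here on the regularity or the topology of $J_u$. The two theorems determine the ground states at large tension. We write $W$ for the renormalized energy of $d$ unit vortices with boundary datum $g$.

\begin{theorem}\label{thmC}
Let $m\in\{2,3,\dots\}\cup\{\infty\}$. As $\lambda\to\infty$,
\begin{equation}\label{expansion}
E^m_\lambda=d\,\ell_m\log\lambda+d\,\kappa_m+\min W+o(1).
\end{equation}
Let $J_\lambda$ be the jump sets of ground states, with $\lambda\to\infty$. Along a subsequence, there are unit vectors $e_1,\dots,e_d$ and points $b_i^\lambda\to b_i$, where $(b_1,\dots,b_d)$ minimizes $W$, such that
\[
\lambda\Hh(J_\lambda)\to d\,\ell_m\qquad\text{and}\qquad \Hh\res\lambda(J_\lambda-b_i^\lambda)\overset{*}{\rightharpoonup}\Hh\res\tfrac{\ell_m}2[-e_i,e_i].
\]
In addition:
\begin{enumerate}
\item[(i)] If $m<\infty$ and $\lambda$ is large enough, then $J_\lambda$ consists of exactly $d$ disjoint polygonal arcs, and has no triple junction. The vertices of the $i$-th arc are $m$ vortices $a_{i,k}$, and $\lambda(a_{i,k}-b_i^\lambda)\to\frac{\ell_m}2\xi_ke_i$. The direction $e_i$ obeys the selection rule \eqref{direction} below.
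\item[(ii)] If $m=\infty$, the rescaled minimizers $u_\lambda(b_i^\lambda+z/\lambda)$ converge in $L^1_\loc(\R^2)$ to a constant multiple of $u_\star(\overline{e_i}z)$.
\end{enumerate}
\end{theorem}

For finite $m$ and fixed large $\lambda$, this describes the limits as $\eps\to0$ of the minimizers of $F_{\eps,\lambda}$. It applies equally to the phase field functional of \cite{GMM}, which has the same $\Gamma$-limit.

Theorem \ref{thmB} contains the result of \cite{BD}. The following statement is thus not new, but its proof becomes short.

\begin{corollary}[Bonnet and David]\label{corBD}
Let $w_0(re^{i\vartheta}):=\sqrt{2r/\pi}\,\sin(\vartheta/2)$ for $|\vartheta|<\pi$. If $w\in SBV_\loc(\R^2)$ agrees with $w_0$ outside a compact subset of $B_R$, then
\[
\int_{B_R}|\nabla w_0|^2\,dx+\Hh(J_{w_0}\cap B_R)\leq\int_{B_R}|\nabla w|^2\,dx+\Hh(J_w\cap B_R).
\]
\end{corollary}

The simple shape found in Theorem \ref{thmC} is selected by the vortex interaction. When the vortices are prescribed, the forest can be as complicated as their number permits.

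\begin{theorem}\label{thmD}
For every $m\geq3$ and $d\geq1$ there are $md$ distinct points $a_k\in\Omega$ such that every minimizer for $\Lambda(a)$ is a single tree, with $md$ endpoints and $md-2$ triple junctions.
\end{theorem}

Connected minimizers were obtained in \cite{GMM} for $2\leq d\leq4$ with $m>d$, and for $m=d=3$. Our construction continues their idea of splitting endpoints, which also appears in \cite{PST}.

Several ingredients of the proofs are classical. The complex linearity of the length of a tripod is Maxwell's formula \cite{GP}, and the equilibrium of charges on a segment is due to Stieltjes \cite[Section 6.7]{Sze}. The capacity bound for connected sets follows from a theorem of Schiffer \cite{Sch}. As far as we recall, translating an isolated piece of a crack is also the idea behind recent announcements on the Mumford-Shah regularity conjecture. We claim no priority for this idea, and we use no result from those works.

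Section \ref{S2} collects the tools. Theorems \ref{thmA} and \ref{thmB} and Corollary \ref{corBD} are proved in Section \ref{S3}, Theorem \ref{thmC} in Section \ref{S4}, and Theorem \ref{thmD} in Section \ref{S5}.

\section{Preliminaries}\label{S2}

\subsection{Conventions and notation}
We follow \cite{AFP} for $SBV$ functions, and $\nabla u$ is the absolutely continuous part of $Du$. We write $\nabla^\perp:=(-\partial_2,\partial_1)$ and $j(u):=u\wedge\nabla u$, so that $|j(u)|=|\nabla u|$ for circle valued maps. A continuum is a connected compact set. The letter $C$ denotes constants independent of $\lambda$. Subsequences are not relabeled.

\subsection{Steiner trees}
We use the following facts from \cite{GP}. A shortest continuum containing finitely many points, called terminals, is a finite tree of segments contained in their convex hull. Its other vertices, the Steiner points, have degree three. Two edges meet at an angle of at least $120^\circ$. Hence no vertex has degree larger than three, and at a vertex of degree three all angles equal $120^\circ$. The tree is \emph{full} if every terminal is an endpoint. A given set of terminals has only finitely many full shortest trees. Each component of a minimizer for $\Lambda(a)$ is a shortest tree for the vortices it contains.

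\subsection{The renormalized energy}
Let $f$ be a conformal map of $\Omega$ onto the unit disc. It is smooth and bi-Lipschitz up to the boundary. Put $\beta:=\frac1d\,g\wedge\partial_\tau g$. Let $\chi$ be harmonic in $\Omega$ with $\partial_\nu\chi=\beta-|f'|$, and set
\[
N(x,y):=\log|f(x)-f(y)|+\log|1-f(x)\overline{f(y)}|+\chi(x)+\chi(y).
\]
Then $\Delta_xN=2\pi\delta_y$ and $\partial_{\nu_x}N=\beta$. By Green's formula, $\int_{\partial\Omega}N(\cdot,y)\beta$ does not depend on $y$, and we fix the additive constant in $\chi$ so that it vanishes. The function
\[
h(x,y):=\log|x-y|-N(x,y)
\]
is smooth, symmetric and bounded from below on $\Omega\times\Omega$, and $h(x,x)\to+\infty$ as $x\to\partial\Omega$. Inserting $\sum_kN(\cdot,a_k)$ in the formula of \cite[Theorem I.7]{BBH} gives
\begin{equation}\label{formW}
\W(a)=-\pi\sum_{k\neq l}\log|a_k-a_l|+\pi\sum_{k,l}h(a_k,a_l).
\end{equation}
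The energy $W(b)$ is given by the same expression, with the same $h$, for $d$ points.

We also recall from \cite[Theorems I.2 and I.7]{BBH} the following fact. Among maps in $H^1(\Omega\setminus\bigcup_i\overline B_r(b_i);\Ss^1)$ equal to $g$ on $\partial\Omega$ and of degree one around each $b_i$, the least Dirichlet energy is
\begin{equation}\label{perforated}
\pi d|\log r|+W(b)+o(1)\qquad\text{as }r\to0.
\end{equation}
The canonical harmonic map has the same expansion \cite[Theorem I.8]{BBH}.

\subsection{Logarithmic energy and capacity}
Let $\mathcal T$ be the space of compactly supported real distributions in $H^{-1}(\R^2)$. For $S,T\in\mathcal T$ we define the charge, the potential and the energy by
\[
q(T):=\langle T,1\rangle,\qquad\phi_T:=T*\log|\cdot|\in H^1_\loc,\qquad I(S,T):=-\langle S,\phi_T\rangle,\qquad I(T):=I(T,T).
\]
The form $I$ is symmetric. At infinity, $\phi_T-q(T)\log|x|$ is harmonic and $O(1/|x|)$. An integration by parts gives
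\begin{equation}\label{energyI}
\frac12\int_{B_R}|\nabla\phi_T|^2\,dx=\pi q(T)^2\log R+\pi I(T)+o(1)\qquad\text{as }R\to\infty .
\end{equation}
In particular, $I$ is positive definite on distributions of charge zero. We denote the logarithmic capacity by $\capa$, see \cite{Ran}. A segment of length $L$ has capacity $L/4$.

\begin{lemma}\label{lemcap}
Let $K$ be a continuum of finite length, not reduced to a point.
\begin{enumerate}
\item[(i)] If $T\in\mathcal T$ is supported in $K$ and $q(T)=1$, then $I(T)\geq-\log\capa K$. Equality holds only for the equilibrium measure $\mu_K$.
\item[(ii)] We have $\capa K\leq\Hh(K)/4$, with equality only if $K$ is a segment.
\end{enumerate}
\end{lemma}

\begin{proof}
The Green function $G:=\phi_{\mu_K}-\log\capa K$ is continuous, nonnegative, and zero on $K$. Hence $\langle T,G\rangle=\lim_{\delta\downar0}\langle T,(G-\delta)_+\rangle=0$. It follows that $I(T,\mu_K)=I(\mu_K)=-\log\capa K$. Therefore $I(T)=I(\mu_K)+I(T-\mu_K)$, which proves (i).

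For (ii), consider first a simple arc $\gamma$ of length $L$, parametrized by arc length. Its equilibrium measure is the image of a probability measure $\tilde\mu$ on $[0,L]$. Since $|\gamma(s)-\gamma(t)|\leq|s-t|$, we have $I(\mu_\gamma)\geq I(\tilde\mu)\geq-\log(L/4)$. In case of equality, $\tilde\mu$ is the arcsine law and $\gamma$ is an isometry.

Now let $\gamma_1$ be any simple arc in $K$. A continuum of finite length is arcwise connected. We can thus add arcs $\gamma_2,\gamma_3,\dots\subset K$, each meeting the union of the previous ones in one point, so that $K_n:=\gamma_1\cup\dots\cup\gamma_n\to K$ in the Hausdorff distance. By Carath\'eodory's kernel theorem, $\capa K_n\to\capa K$. Schiffer's theorem \cite{Sch} states that $\capa(A\cup B)\leq\capa A+\capa B$ for continua with a common point. Consequently
\[
\capa K\leq\capa\gamma_1+\tfrac14\big(\Hh(K)-\Hh(\gamma_1)\big)\leq\tfrac14\Hh(K).
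\]
If equality holds, every simple arc in $K$ is a segment, and so $K$ is a segment.
\end{proof}

\begin{lemma}\label{lemT}
Let $u$ be a unit vortex belonging to $H^1_\loc(\R^2\setminus K)$ for some compact set $K$. Then $T:=\frac1{2\pi}\curl j(u)\in\mathcal T$ is supported in $K$, and $q(T)=1$. Every relatively open and closed subset of $K$ carries an integer charge. Moreover $D(u)\geq\pi I(T)$, with equality if and only if $j(u)=\nabla^\perp\phi_T$.
\end{lemma}

\begin{proof}
The field $j(u)$ is curl free outside $K$. The charge of an open and closed subset of $K$ is the degree of $u$ along the boundary of a generic smooth neighborhood of it. This gives the first claims.

Write $j(u)=\nabla^\perp\phi_T+\nabla\zeta$ with $\zeta\in H^1_\loc$. Let $\phi^0$ be a smooth radial function equal to $\log|x|$ for $|x|\geq1$. Then $\int_{B_R}\nabla^\perp\phi^0\cdot\nabla\zeta=0$ for every $R$, and $\nabla(\phi_T-\phi^0)\in L^2(\R^2)$. So the cross term in $\int_{B_R}|j(u)|^2$ is bounded by $C\|\nabla\zeta\|_{L^2(B_R)}$, and $D(u)=\infty$ unless $\nabla\zeta\in L^2(\R^2)$. In the latter case the cross term tends to zero, because gradients and divergence free fields are orthogonal in $L^2(\R^2)$. By \eqref{energyI}, $D(u)=\pi I(T)+\frac12\int|\nabla\zeta|^2$.
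\end{proof}

\subsection{A density result}

\begin{lemma}\label{lemdens}
Let $u\in SBV^2_\loc(\R^2;\Ss^1)$ with $J_u\subset B_R$. There are compact sets $K_n\subset B_{2R}$ with finitely many components, and maps $u_n\in H^1_\loc(\R^2\setminus K_n;\Ss^1)$ equal to $u$ outside $B_{2R}$, such that
\[
\|u_n-u\|_{L^2}+\|\nabla u_n-\nabla u\|_{L^2}\to0\qquad\text{and}\qquad\limsup_n\Hh(K_n)\leq\Hh(J_u).
\]
\end{lemma}

\begin{proof}
Let $Q$ be an open square containing $\overline B_{3R}$. The theorem of Cortesani and Toader \cite[Theorem 3.1]{CT} provides finite unions of segments $S_n$, and uniformly bounded $\R^2$-valued maps $v_n\in\bigcap_kW^{k,\infty}(Q\setminus S_n)$. They satisfy $v_n\to u$ and $\nabla v_n\to\nabla u$ in $L^2(Q)$. Moreover $\limsup_n\Hh(S_n\cap\overline A)\leq\Hh(J_u\cap\overline A)$ for every open $A\Subset Q$.

Since $|u|=1$, we have $\nabla|v_n|\to0$ in $L^1(Q)$. By the coarea formula, there are levels $s_n\in(\frac14,\frac12)$ with $\Hh(\{|v_n|=s_n\}\setminus S_n)\to0$. The lines containing the segments of $S_n$ cut $Q$ into finitely many convex cells, and $v_n$ is smooth up to the boundary of each cell. By Sard's theorem, we may take $s_n$ to be a regular value of $|v_n|$ on every cell and every side, and not a value at a vertex. The level set is then a finite union of arcs.

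Let $K_n$ be the union of $S_n$ and of these closed arcs. Set $u_n:=v_n/|v_n|$ where $|v_n|>s_n$, and $u_n:=1$ elsewhere. Then $(u_n,\nabla u_n)\to(u,\nabla u)$ in measure and $|\nabla u_n|\leq4|\nabla v_n|$, so the convergence holds in $L^2(Q)$.

The length of $K_n$ in $B_{2R}\setminus B_R$ tends to zero. Along a subsequence we can thus find $r\in(R,2R)$ such that $K_n\cap\partial B_r=\emptyset$ and $u_n\to u$ in $H^1(\partial B_r)$. On this circle $u_n=ue^{i\psi_n}$, with $\psi_n\to0$ in $H^1$. Outside $B_r$, we discard $K_n$ and replace $u_n$ by $ue^{i\eta\psi_n}$. Here $\psi_n$ is extended by $0$-homogeneity, and $\eta\in C_c^\infty(B_{2R})$ equals one on $B_r$.
\end{proof}

\section{The isolated vortex}\label{S3}

\subsection{Proof of Theorem \ref{thmA}}
Let $z$ be a local minimizer of $\mathcal S_m$, so that the $z_k$ are distinct. Let $\Gamma$ be a shortest tree for $z$, and put $V(z):=\prod_{k<l}(z_k-z_l)$.

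\step1 We show that $\Gamma$ has no vertex of degree three. Suppose that there is one, which may be a Steiner point or a terminal. Let $\omega:=e^{2i\pi/3}$. After a rigid motion, the vertex is the origin, and two of its neighbors are $p_1=r_1\overline\omega$ and $p_2=r_2\omega$ with $r_1,r_2>0$. Removing the open edges $(0,p_1)$ and $(0,p_2)$ leaves three trees $A_0\ni0$, $A_1\ni p_1$ and $A_2\ni p_2$. Both $A_1$ and $A_2$ contain terminals.

For small $t\in\C$, translate $A_1$ by $\overline\omega t$ and $A_2$ by $-\omega t$, and keep $A_0$ fixed. Call $z(t)$ the new configuration. The points $p_1,p_2$ become $p_1(t)=\overline\omega(r_1+t)$ and $p_2(t)=\omega(r_2-t)$. Joining them directly to the origin costs $|r_1+t|+|r_2-t|$, so
\begin{equation}\label{len1}
\St(z(t))\leq\St(z)+O(|t|^2).
\end{equation}
If $\operatorname{Im}t\leq0$, we join $0$, $p_1(t)$ and $p_2(t)$ to the real point $c:=\frac2{\sqrt3}\operatorname{Im}t$ instead. Since
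\[
p_1(t)-c=\overline\omega\big(r_1+\operatorname{Re}t+\tfrac c2\big),\qquad p_2(t)-c=\omega\big(r_2-\operatorname{Re}t+\tfrac c2\big),
\]
the three segments have total length $-c+(r_1+r_2+c)=r_1+r_2$. Hence
\begin{equation}\label{len2}
\St(z(t))\leq\St(z)\qquad\text{if }\operatorname{Im}t\leq0.
\end{equation}

The function $p(t):=V(z(t))/V(z)$ is a polynomial with $p(0)=1$. It is not constant, because the factor formed by a terminal of $A_1$ and a terminal of $A_2$ is not. Local minimality and \eqref{len1} give $|p(t)|\leq1+O(|t|^2)$, so $p'(0)=0$. Thus $p(t)=1+\alpha t^k+O(|t|^{k+1})$ with $\alpha\neq0$ and $k\geq2$. As $k\geq2$, the open lower half plane contains a ray on which $\operatorname{Re}(\alpha t^k)>0$. On this ray $|p(t)|>1$ for small $t$. By \eqref{len2} we get $\mathcal S_m(z(t))<\mathcal S_m(z)$, a contradiction.

\step2 By Step 1, $\Gamma$ is a simple polygonal arc whose vertices are the $z_k$. Suppose that it is not straight. The carpenter's rule theorem \cite[Theorem 1]{CDR} gives a continuous motion of the arc which preserves the lengths of the edges. Along it no mutual distance decreases, and some increase strictly from the start. This lowers $\mathcal S_m$, so $\Gamma$ is straight. (For a global minimizer it is enough to lay the arc along a line.)

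\step3 On ordered collinear configurations, $\mathcal S_m$ is a strictly convex function of the gaps, so it has at most one critical point. Criticality under dilations reads $\St(z)=\frac\pi{m^2}m(m-1)=\ell_m$.

Rescale the endpoints to $\pm1$, and let $P$ be the monic polynomial vanishing at the points. At an inner point $x_k$, criticality reads $\sum_{l\neq k}(x_k-x_l)^{-1}=0$, that is, $P''(x_k)=0$. Hence $(1-x^2)P''=-m(m-1)P$, and $P$ is a multiple of $(1-x^2)P_{m-1}'$.

Finally, $\mathcal S_m\geq\St-\ell_m\log\St$, and $\mathcal S_m\to\infty$ when two points collide while $\St$ stays bounded. So the sublevel sets of $\mathcal S_m$ are compact modulo translations, and the minimum is achieved. Its value is $\kappa_m$. Applying $\mathcal S_m\geq\kappa_m$ to $z$ rescaled so that $\St(z)=\ell_m$ gives \eqref{FS}. \qed

\subsection{Proof of Theorem \ref{thmB}: the lower bound}
Suppose that $T_1,T_2\in\mathcal T$ are supported in compact sets $K_1,K_2$. Let $T_1^t$ be the translate of $T_1$ by $t\in\C$, and let
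\begin{equation}\label{deff}
\Phi(t):=I(T_1^t,T_2)=-\langle T_1,\phi_{T_2}(\cdot+t)\rangle .
\end{equation}
Translations are continuous in $H^1_\loc$, so $\Phi$ is continuous on $\C$. It is harmonic outside the compact set $K_2-K_1$, and
\begin{equation}\label{fasym}
\Phi(t)=-q(T_1)q(T_2)\log|t|+O(1/|t|)\qquad\text{as }|t|\to\infty .
\end{equation}

\begin{proposition}\label{propEarn}
Let $K$ be a compact set of finite length with finitely many components. Let $T\in\mathcal T$ be supported in $K$, with $q(T)=1$ and with an integer charge on each component. Then $I(T)\geq\log\big(4/\Hh(K)\big)$.
\end{proposition}

\begin{proof}
We argue by induction on the number of components. For one component this is Lemma \ref{lemcap}, since a point supports no nonzero element of $\mathcal T$.

Otherwise, let $K_1$ be a component, let $K_2:=K\setminus K_1$, and split $T=T_1+T_2$ accordingly. Since $q(T_1)$ is an integer,
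\[
q(T_1)q(T_2)=q(T_1)\big(1-q(T_1)\big)\leq0 .
\]
By \eqref{fasym}, either $\Phi\to+\infty$ at infinity, or $\Phi$ extends harmonically to the point at infinity. In both cases the minimum principle shows that $\Phi$ attains its minimum at some $t\in K_2-K_1$. For this $t$,
\[
I(T_1^t+T_2)=I(T_1)+I(T_2)+2\Phi(t)\leq I(T).
\]
The sets $K_1+t$ and $K_2$ intersect. Their union has therefore fewer components than $K$, and no greater length. Each of its components carries an integer charge. The induction hypothesis concludes the proof.
\end{proof}

Let now $u$ be a unit vortex with $D(u)<\infty$. If $J_u$ is bounded, apply Lemma \ref{lemT} and Proposition \ref{propEarn} to the maps $u_n$ of Lemma \ref{lemdens}. Letting $n\to\infty$ gives \eqref{sharp}.

In general, consider a radius $r$ such that $u=e^{i(\vartheta+\psi(\vartheta))}$ on $\partial B_r$, with $\psi\in H^1$ periodic and of mean $\overline\psi$. Set
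\[
X(r):=\frac12\int_0^{2\pi}(\psi')^2\,d\vartheta=\frac r2\int_{\partial B_r}|\partial_\tau u|^2\,d\Hh-\pi .
\]
Define $u^r:=u$ in $B_r$, and $u^r:=\exp i\big(\vartheta+\overline\psi+\frac r{|x|}(\psi-\overline\psi)\big)$ outside. For almost every such $r$, this is a unit vortex with jump set $J_u\cap B_r$. By Wirtinger's inequality,
\[
\pi\log\frac4{\Hh(J_u)}\leq D(u^r)\leq\frac12\int_{B_r}|\nabla u|^2\,dx-\pi\log r+X(r).
\]
Since $D(u)<\infty$, the function $X(r)/r$ is integrable over the admissible radii $r\geq1$. So $X(r)\to0$ along a sequence $r\to\infty$, and \eqref{sharp} follows.

The function $L\mapsto L+\pi\log(4/L)$ has its minimum $\kappa_\infty$ at $L=\pi$ only. Hence $\M\geq\kappa_\infty$. For $K=[-\pi/2,\pi/2]$ we have $j(u_\star)=\nabla^\perp\phi_{\mu_K}$. Thus $D(u_\star)=\pi\log(4/\pi)$ and $\M(u_\star)=\kappa_\infty$.

\subsection{Proof of Theorem \ref{thmB}: the equality case}
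Let $u$ be a unit vortex with $\M(u)=\kappa_\infty$. By the lower bound, $u$ is minimizing under compactly supported perturbations.

\step1 We show that $J_u$ agrees with a compact set up to an $\Hh$-null set. This is a planar form of the monotonicity argument of \cite{BL}. For fixed $x$, let
\[
e(x,r):=\frac12\int_{B_r(x)}|\nabla u|^2\,dy+\Hh(J_u\cap B_r(x)).
\]
For almost every $r$, the derivative $e'=\partial_re$ is at least $\frac12\int_{\partial B_r(x)}|\nabla u|^2$ plus the number of jump points on the circle.

Suppose that $r\leq1$ and $e'<1$. Then $u$ has no jump on the circle. Its degree there is zero, since otherwise $e'\geq\pi/r$. Comparing $u$ with the harmonic extension of its phase gives $e\leq re'$. Hence
\[
e'\geq\min\{1,e/r\}\qquad\text{for a.e. }r\in(0,1).
\]
As $e$ is nondecreasing, an inequality $e(x,r)>\theta r$ with $\theta<1$ therefore persists for all larger radii up to $1$.

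Let $K':=\{x:e(x,r)\geq r\text{ for all }r\leq1\}$, which is a closed set. We have just shown that $\limsup_{r\to0}e(x,r)/r<1$ outside $K'$. On the other hand, $e(x,r)/r$ tends to $2$ at $\Hh$-a.e. point of $J_u$, and to $0$ at $\Hh$-a.e. other point \cite[Section 2.9]{AFP}. So $\Hh(K'\triangle J_u)=0$. Since $\M(u)<\infty$, we have $e(x,1)\to0$ as $|x|\to\infty$, and $K'$ is bounded.

Let $K\subset K'$ be the support of $\Hh\res J_u$. Then $\Hh(K)=\Hh(J_u)$, and every nonempty relatively open subset of $K$ has positive length. Lemma \ref{lemT} applies, and we let $T$ be the distribution it provides.

\step2 We show that $K$ is connected. Otherwise $K=K_1\cup K_2$, with disjoint nonempty compact sets. We may assume that $K_1$ contains a point of $K$ of maximal modulus. Then $K_1$ meets the unbounded component $U$ of $\R^2\setminus K_2$. After transferring $K_1\setminus U$ to $K_2$, we have $K_1\subset U$.

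Split $T=T_1+T_2$, and put $j_i:=\nabla^\perp\phi_{T_i}$. The field $j_i$ is smooth and curl free outside $K_i$. By Lemma \ref{lemT}, its circulations belong to $2\pi\Z$. Hence $j_i=j(u_i)$ for a smooth map $u_i:\R^2\setminus K_i\to\Ss^1$, which belongs to $SBV^2_\loc(\R^2)$ by \cite[Proposition 4.4]{AFP}.

For small $t$, the map $v^t:=u_1(\cdot-t)\,u_2$ is a unit vortex whose jump set lies in $(K_1+t)\cup K_2$. With $\Phi$ as in \eqref{deff},
\begin{equation}\label{chain}
\kappa_\infty\leq\M(v^t)\leq\pi I(T)+\Hh(K)+2\pi\big(\Phi(t)-\Phi(0)\big)\leq\kappa_\infty+2\pi\big(\Phi(t)-\Phi(0)\big).
\end{equation}
The harmonic function $\Phi$ has thus a local minimum at $0$, and it is constant near $0$. All the inequalities in \eqref{chain} are then equalities. In particular each $v^t$ is a minimizer, and $\Hh(J_{u_1})=\Hh(K_1)>0$.

Let $\zeta\in SBV^2\cap L^\infty$ be real valued, supported in a small neighborhood of $K_1$, with $J_\zeta\subset K_1$. Varying $v^t$ by the factor $e^{is\zeta(\cdot-t)}$ gives $\int(j_1+j_2(\cdot+t))\cdot\nabla\zeta=0$. Subtract the same identity for $t=0$. We obtain
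\[
\int Z_t\cdot\nabla\zeta\,dx=0,\qquad\text{where }Z_t:=j_2(\cdot+t)-j_2 .
\]
The field $Z_t$ is smooth and divergence free near $K_1$, so also $\int Z_t\cdot dD\zeta=0$. Hence $\int_{J_\zeta}(\zeta^+-\zeta^-)Z_t\cdot\nu\,d\Hh=0$. Take for $\zeta$ the real and imaginary parts of $\eta u_1$, with $\eta$ an arbitrary smooth cut-off. It follows that $Z_t\cdot\nu=0$ almost everywhere on $J_{u_1}$.

Letting $t\to0$ along sequences on the two axes, we get $\partial_1j_2\cdot\nu=\partial_2j_2\cdot\nu=0$ almost everywhere on $J_{u_1}$. The matrix $\nabla j_2$ is symmetric and trace free, so it vanishes wherever it is singular. The holomorphic function $\partial_z^2\phi_{T_2}$ thus vanishes on a subset of $K_1$ of positive length, and therefore on all of $U$.

From the behavior at infinity we deduce that $q(T_2)=0$ and $\phi_{T_2}=0$ in $U$. Then $I(T_1,T_2)=0$ and $I(T_2)\geq0$. So $u_1$ is a unit vortex with
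\[
\M(u_1)\leq\pi I(T)+\Hh(K_1)=\kappa_\infty-\Hh(K_2)<\kappa_\infty,
\]
a contradiction.

\step3 Since $K$ is a continuum, Lemmas \ref{lemT} and \ref{lemcap} give
\[
\kappa_\infty=\M(u)\geq\pi I(T)+\Hh(K)\geq-\pi\log\capa K+\Hh(K)\geq\pi\log\frac4{\Hh(K)}+\Hh(K)\geq\kappa_\infty .
\]
So $K$ is a segment of length $\pi$, $T=\mu_K$ and $j(u)=\nabla^\perp\phi_{\mu_K}$. This identifies $u$. \qed

\subsection{Proof of Corollary \ref{corBD}}
Let $c:=\pi/2$. Near $c$ we have $u_\star=e^{i\theta}$ with $\theta=\operatorname{Im}\operatorname{arccosh}(z/c)$. The function $\operatorname{arccosh}(z/c)$ is an odd analytic function of $\sqrt{z-c}$, with derivative $\sqrt{2/c}$ at the origin. Consequently
\[
w_\delta(y):=\frac{\theta(c+\delta y)}{\sqrt{2\delta}}\longrightarrow w_0\qquad\text{in }H^1\big(B_{2R}\setminus(-\infty,0]\big)\text{ as }\delta\to0 .
\]
We may assume that $w$ has finite energy in $B_R$. Let $\eta$ be smooth, equal to $0$ on $B_R$ and to $1$ near $\partial B_{2R}$. The function $\widetilde w_\delta:=w+\eta(w_\delta-w_0)$ agrees with $w_\delta$ near $\partial B_{2R}$, and its jump set is contained in $J_w$. Replace $u_\star$ in $B_{2R\delta}(c)$ by $\exp\big(i\sqrt{2\delta}\,\widetilde w_\delta((z-c)/\delta)\big)$. After division by $\delta$, Theorem \ref{thmB} yields
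\[
\int_{B_{2R}}|\nabla w_\delta|^2\,dx+2R\leq\int_{B_{2R}}|\nabla\widetilde w_\delta|^2\,dx+\Hh(J_w\cap B_{2R}).
\]
Letting $\delta\to0$ proves the corollary. \qed

\begin{remark}
Suppose that length is weighted by a function of the tangent direction whose minimum is $1$, as in the lattice model of \cite{BCDP}. The weighted energy dominates the isotropic one. Hence the global minimizers are those of Theorems \ref{thmA} and \ref{thmB} which point in a direction of least weight.
\end{remark}

\section{Structure of minimizers at large $\lambda$}\label{S4}

\subsection{Proof of Theorem \ref{thmC} for finite $m$}\mbox{}

\step1 We split the energy. Arrange $md$ points in $d$ groups of $m$, written $a_{i,k}=b_i+z_{i,k}/\lambda$ with $\sum_kz_{i,k}=0$. Set $h_{ii}:=h$, set $h_{ij}(x,y):=h(x,y)-\log|x-y|$ for $i\neq j$, and let
\[
\Psi(a):=\frac\pi{m^2}\sum_{i,j}\sum_{k,l}h_{ij}(a_{i,k},a_{j,l}).
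\]
This function is bounded from below. It is smooth as long as different groups are disjoint, and it equals $W(b)$ when each group is collapsed to $b_i$. It tends to $+\infty$ when a point approaches $\partial\Omega$ or a point of another group.

The union of shortest trees for the groups is admissible for $\Lambda$. By \eqref{formW},
\begin{equation}\label{split}
\frac1{m^2}\W(a)+\lambda\Lambda(a)\leq d\,\ell_m\log\lambda+\sum_{i=1}^d\mathcal S_m(z_i)+\Psi(a).
\end{equation}
Equality holds if the groups are those determined by the components of a minimizing forest. Choosing for $b$ a minimizer of $W$ and for each $z_i$ a minimizer of $\mathcal S_m$ gives the upper bound in \eqref{expansion}.

\step2 Consider a ground state. Suppose that the $i$-th component of its forest has length $L_i$ and contains $mq_i$ vortices, and put $c_i:=\pi q_i(q_i-1/m)$. Two vortices of this component are at distance at most $L_i$. All the other terms of \eqref{formW} are bounded from below. Hence
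\[
E^m_\lambda\geq\sum_i(\lambda L_i-c_i\log L_i)-C\geq\Big(d\,\ell_m+\pi\sum_iq_i(q_i-1)\Big)\log\lambda-C .
\]
For large $\lambda$, the upper bound forces $q_i=1$ for every $i$. So \eqref{split} is an equality, and
\[
\sum_i\mathcal S_m(z_i^\lambda)+\Psi(a^\lambda)\leq d\,\kappa_m+\min W+o(1).
\]
Each term on the left is then bounded. Along a subsequence, $z_i^\lambda$ converges to a configuration of distinct points, and $b^\lambda$ converges to a $d$-tuple $b$ of distinct points of $\Omega$. Passing to the limit proves \eqref{expansion}. It also shows that $b$ minimizes $W$ and that each $\lim z_i^\lambda$ minimizes $\mathcal S_m$. By Theorem \ref{thmA}, $z_{i,k}^\lambda\to\frac{\ell_m}2\xi_ke_i$ after relabeling.

\step3 We exclude Steiner points. The rescaled $i$-th tree lies in the convex hull of $z_i^\lambda$. So it lies in a strip of width $\delta_\lambda\to0$, which we take to be horizontal. At a Steiner point, one of the three outgoing unit vectors has vertical component at least $1/2$. Following such edges, we reach a terminal after a path of length at most $2\delta_\lambda$. Going downwards in the same way, we reach a different terminal. These two terminals are at distance at most $4\delta_\lambda$, which is impossible for large $\lambda$.

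The vertices of the tree are therefore the terminals, and its length tends to $\ell_m$. On the limit configuration, the only spanning tree of length $\ell_m$ is the path through consecutive points. Hence the tree is this path for large $\lambda$. The convergence of the measures follows.

\step4 It remains to determine the directions. Let $U_i(x):=\sum_jh_{ij}(x,b_j)$. This is the potential exerted at $x$ by the boundary and by the other strings, and it is harmonic near $b_i$. We claim that
\begin{equation}\label{direction}
\nabla^2U_i(b_i)[e_i,e_i]=\min_{|e|=1}\nabla^2U_i(b_i)[e,e].
\end{equation}
This fixes the direction of the string whenever $\nabla^2U_i(b_i)\neq0$.

Rotating the $i$-th group about its barycenter changes only the term $\Psi$ on the right of \eqref{split}. By minimality, it cannot decrease $\Psi$. Expand $\Psi$ in the variables $z_{i,k}/\lambda$, with the other groups fixed. Since $\sum_kz_{i,k}=0$, the linear terms and the terms containing mixed derivatives of $h$ cancel. The part of $\Psi$ which depends on $z_i$ is thus
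\[
\frac{\pi}{m\lambda^2}\sum_k\nabla^2U_i(b_i)[z_{i,k},z_{i,k}]+o(\lambda^{-2}).
\]
Multiplying by $\lambda^2$ and passing to the limit gives \eqref{direction}. \qed

\subsection{Proof of Theorem \ref{thmC} for $m=\infty$}
Minimizers exist by the compactness and semicontinuity theorems in $SBV$ \cite[Theorems 4.7 and 4.8]{AFP}. We extend every competitor outside $\Omega$ by $g\circ\Pi$, where $\Pi$ is the projection onto $\overline\Omega$. The set $J$ is then the jump set of the extension.

\step1 We prove the upper bound. Let $b$ minimize $W$, and let $u_b$ be its canonical harmonic map. Near $b_i$ we have $u_b=\alpha_i\frac{x-b_i}{|x-b_i|}e^{i\psi_i}$, where $|\alpha_i|=1$, $\psi_i$ is smooth and $\psi_i(b_i)=0$. Use $u_b$ outside the discs $B_r(b_i)$, use $\alpha_iu_\star(\lambda(x-b_i))$ in $B_{r/2}(b_i)$, and interpolate the phases in between. Letting $\lambda\to\infty$ and then $r\to0$ gives
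\[
E^\infty_\lambda\leq\pi d\log\lambda+d\,\kappa_\infty+\min W+o(1).
\]

\step2 We locate the vortices of a minimizer $u_\lambda$. Fix $R_0$ with $\overline\Omega\subset B_{R_0}$. By Lemma \ref{lemdens} there are a map $w_\lambda$ and a compact set $K_\lambda\subset B_{2R_0}$ with finitely many components such that
\[
\|w_\lambda-u_\lambda\|_{L^2}+\|\nabla w_\lambda-\nabla u_\lambda\|_{L^2}\leq\lambda^{-2},\qquad\Hh(K_\lambda)\leq\Hh(J_\lambda)+\lambda^{-2}.
\]
The Dirichlet energies of $w_\lambda$ and $u_\lambda$ differ by $o(1)$ on every subset of $A:=B_{2R_0+2}$.

Cover $K_\lambda$ by finitely many disjoint closed discs with total radius $\rho_0:=\Hh(K_\lambda)+1/\lambda$. The ball construction of Jerrard and Sandier \cite[Chapter 4]{SS} dilates and merges these discs. It produces increasing families $\mathcal B_\rho$ of disjoint discs with total radius $\rho\in[\rho_0,1]$, such that
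\[
\int_{\rho_0}^1Y(\rho)\frac{d\rho}\rho\leq\frac12\int_A|\nabla w_\lambda|^2\,dx,\qquad Y(\rho):=\sum_{B\in\mathcal B_\rho}\frac{r_B}2\int_{\partial B}|\nabla w_\lambda|^2\,d\Hh .
\]
Here $r_B$ is the radius of $B$. Let $d_B$ be the degree of $w_\lambda$ on $\partial B$. Then $\sum d_B=d$, so $Y\geq\pi\sum d_B^2\geq\pi d$. By Step 1,
\[
\lambda\rho_0-\pi d\log(\lambda\rho_0)+\int_{\rho_0}^1(Y-\pi d)\frac{d\rho}\rho\leq C .
\]
It follows that $\rho_0\leq C/\lambda$, and that $Y(\rho_1)<\pi(d+1)$ for some $\rho_1\leq C/\lambda$. So exactly $d$ discs of $\mathcal B_{\rho_1}$ have degree one, and all the others have degree zero. Let $b_i^\lambda$ be the centers of the former. We may assume that $b_i^\lambda\to b_i$.

The points $b_i$ are distinct. To see this, restart the construction from $\mathcal B_{\rho_1}$ together with the discs $\overline B_{1/\lambda}(b_i^\lambda)$. At total radius $\rho$, the disc containing $b_i^\lambda$ now contains $B_{\rho/C}(b_i^\lambda)$, and the degree of each disc is the number of centers in it. If $b_i=b_j$ with $i\neq j$, then $Y\geq\pi(d+2)$ on an interval $(o(1),1)$. The energy would exceed $\pi d\log\lambda$ by an unbounded amount, contrary to Step 1.

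Fix a small $r$ and a large $R$. The circles $\partial B_s(b_i^\lambda)$ with $R/\lambda<s<r$ avoid $\mathcal B_{\rho_1}$, except for a set of radii of measure at most $C/\lambda$. On those that do, $w_\lambda$ has degree one. Therefore
\begin{equation}\label{neck}
\frac12\int_{B_r(b_i^\lambda)\setminus B_{R/\lambda}(b_i^\lambda)}|\nabla u_\lambda|^2\,dx\geq\pi\log\frac{r\lambda}R-\frac CR-o(1).
\end{equation}

\step3 We pass to the limit. By \eqref{neck} and Step 1, the energy in $A$ outside these annuli is at most $\pi d\log(R/r)+C$. Also $\lambda\Hh(J_\lambda)\leq C$, and we may assume that this quantity has a limit $L$. Compactness in $SBV$ gives, in $L^2_\loc$,
\[
u_\lambda\to u_\infty\in H^1_\loc(A\setminus\{b_1,\dots,b_d\};\Ss^1),\qquad u_\lambda(b_i^\lambda+\cdot/\lambda)\to v_i\in SBV^2_\loc(\R^2;\Ss^1).
\]
The maps $w_\lambda$ have the same limits. By lower semicontinuity, $\sum_i\Hh(J_{v_i})\leq L$.

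Degrees pass to the limit on any circle along which a subsequence avoids $\mathcal B_{\rho_1}$ and converges weakly in $H^1$. By Fatou's lemma, this happens on almost every small circle about $b_i$. After rescaling, it happens for all radii outside a set of finite measure. Thus $u_\infty$ has degree one about $b_i$, and $v_i$ is a unit vortex.

Since $u_\infty=g\circ\Pi$ outside $\Omega$, we have $b_i\in\overline\Omega$. Suppose that $b_i\in\partial\Omega$. On $\partial B_s(b_i)$ the phase would turn by $2\pi-O(s)$ along a set of length at most $\pi s$. This vortex would then cost $2\pi|\log r|-C$ outside $B_r(b_i)$, while each of the others costs at least $\pi|\log r|-C$. That contradicts the bound $\pi d|\log r|+C$. So $b_i\in\Omega$.

We now add up the contributions. By \eqref{neck} and lower semicontinuity,
\begin{multline*}
\liminf_{\lambda\to\infty}\big(E^\infty_\lambda-\pi d\log\lambda\big)\geq\Big\{\frac12\int_{\Omega\setminus\bigcup_iB_r(b_i)}|\nabla u_\infty|^2\,dx-\pi d|\log r|\Big\}\\
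+\sum_i\Big\{\frac12\int_{B_R}|\nabla v_i|^2\,dx-\pi\log R\Big\}+L-\frac CR .
\end{multline*}
Let $r\to0$ and $R\to\infty$. By \eqref{perforated}, the lower limit is at least
\[
W(b)+\sum_i\M(v_i)+\Big(L-\sum_i\Hh(J_{v_i})\Big).
\]
Theorem \ref{thmB} and Step 1 now give \eqref{expansion}. They also show that $b$ minimizes $W$, that $\M(v_i)=\kappa_\infty$, and that $L=\sum_i\Hh(J_{v_i})=\pi d$. So each $v_i$ is a copy of $u_\star$, and we shift $b_i^\lambda$ by $O(1/\lambda)$ to center it. The length of the jump set is lower semicontinuous on open sets, and the total length converges. This gives the convergence of the measures. \qed

\begin{remark}
The tension has to be large in Theorem \ref{thmC}(i). Take the unit disc with $g(x)=x$ and $m=3$. As $\lambda\to0$, the vortices converge to a minimizer of $\W$, which is an equilateral triangle \cite{ILR}. The ground state then has a triple junction. We do not determine where the transition occurs. For $m=\infty$, we do not prove that $J_\lambda$ consists of exactly $d$ arcs at finite $\lambda$.
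\end{remark}

\section{Structure of $\Lambda$-minimizers}\label{S5}

We prove Theorem \ref{thmD} by allowing multiple charges. A \emph{configuration} is a finite set $X\subset\C$ whose points carry nonzero charges in $\Z/m\Z$, with total charge zero. A compact set containing $X$ is admissible if each of its components has total charge zero. Let $\Lambda(X)$ be the least length of an admissible set. We always discard components without terminals, so minimizers are finite unions of shortest trees. We say that $X$ is \emph{full} if every minimizer is a single full tree.

\begin{lemma}\label{lemsplit}
Let $X$ be full. Suppose that the charge of $x\in X$ is $q_++q_-$, with $q_\pm\neq0$. Then $x$ can be replaced by two points of charges $q_+$ and $q_-$ in such a way that the new configuration is full.
\end{lemma}

\begin{proof}
\emph{Step 1.} We first fix the direction of the last edge. Take a minimizer for $X$, and let $e$ be the unit direction of its edge ending at $x$. Choose $y$ inside this edge, distinct from the vertices of the finitely many minimizers for $X$. Let $X_y$ be obtained by moving $x$ to $y$. Then $\Lambda(X_y)\leq\Lambda(X)-|x-y|$.

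If $\Gamma$ is a minimizer for $X_y$, then $\Gamma\cup[y,x]$ is admissible for $X$. It is therefore a minimizer for $X$, and $\Gamma\cap[y,x]$ has zero length. In a full tree, a segment cannot pass through a vertex. So $[y,x]$ is a proper part of the last edge of this tree. Hence $\Gamma$ is a full tree, and it arrives at $y$ in the direction $e$.

\step2 Replace $y$ by $y_\pm:=y\pm i\delta e$, with charges $q_\pm$. Let $\Gamma_\delta$ be minimizers for the new configurations, along any sequence $\delta\to0$. It is enough to show that $\Gamma_\delta$ is a full tree along a subsequence.

We may assume that the combinatorial type of $\Gamma_\delta$ is constant and that its vertices converge. The union $\Gamma$ of the limit edges is admissible for $X_y$, and $\Hh(\Gamma_\delta)\leq\Lambda(X_y)+2\delta$. So $\Gamma$ is a minimizer for $X_y$, and the limit edges do not overlap.

Call \emph{cluster} at $p$ the graph formed by the vertices converging to $p$ and the edges between them. The number of edges leaving the cluster is at most the degree of $p$ in $\Gamma$. Each component of a cluster has an outgoing edge, because it cannot be a component of $\Gamma_\delta$: its terminals, if any, have nonzero total charge. There are three cases.
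\begin{itemize}
\item The point $p$ is not a terminal. A component made of $k$ Steiner points has $k+2$ outgoing edges. So the cluster is a single Steiner point, and $p$ is a triple junction of $\Gamma$.
\item The point $p$ is a terminal other than $y$. There is only one outgoing edge. The cluster is then reduced to this terminal, which is an endpoint of $\Gamma_\delta$.
\item We have $p=y$. There is one outgoing edge, whose direction tends to $-e$. If it started from $y_+$ or $y_-$, it would meet the edge $[y_+,y_-]$ at an angle tending to $90^\circ$, which is excluded. So it starts from a Steiner point joined to the two endpoints $y_\pm$.
\end{itemize}
All clusters are connected, and contracting them turns $\Gamma_\delta$ into the tree $\Gamma$. Hence $\Gamma_\delta$ is a full tree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmD}]
Represent charges by integers in $\{1,\dots,m-1\}$. Two points with charges $1$ and $m-1$ form a full configuration, in which the sum of the charges is $m$.

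Since $m\geq3$, Lemma \ref{lemsplit} allows us to replace a charge $1$ by the charges $2$ and $m-1$, and then the charge $2$ by two charges $1$. This increases the sum by $m$. We repeat the operation until the sum is $md$. We then split each charge $q\geq2$ into $q-1$ and $1$, until all the charges are equal to $1$.

The result is a full configuration of $md$ unit charges, which a similarity places inside $\Omega$. A full tree with $md$ endpoints has $md-2$ triple junctions.
\end{proof}

\end{document}
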